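# Degenerate Kleinian groups with uncountably many Patterson–Sullivan measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sullivan and Bishop–Jones showed that a degenerate end of bounded geometry carries only one conformal density of dimension two. We show that without bounded geometry both uniqueness and finiteness fail. In every genus $g\ge3$ there are singly degenerate surface groups without parabolics whose limit sets carry a continuum of ergodic conformal densities of dimension two. Such groups are dense in the boundary of every Bers slice. The construction uses long runs of moves in proper subsurfaces to prescribe the shapes of the Margulis tubes.

## 1 Introduction

This paper concerns the conformal measures on the limit set of a degenerate Kleinian group, and their dependence on the internal geometry of the quotient manifold. We show that a single degenerate end can produce uncountably many ergodic measures of the critical dimension.

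The background is the uniqueness problem for Patterson–Sullivan measures. For a geometrically finite group this measure is unique up to scale [18]. Sullivan [17] proved uniqueness also for a class of singly degenerate surface groups of bounded geometry, by applying Harnack's inequality to cross-sections of the end. Bishop and Jones [3] extended this to tame groups with nonempty domain of discontinuity and injectivity radius bounded below: there is exactly one ergodic density for each degenerate end. Anderson, Falk and Tukia [2] decomposed conformal densities according to ends with no assumption on the injectivity radius, but this does not determine how many densities an end carries. As far as we know, it has remained open whether the number is always one, or even always finite.

Our approach comes from Minsky's paper [13], which relates the internal geometry of a surface group to the curve complexes of subsurfaces. He shows that a large coefficient $d_Y$ in a subsurface $Y$ forces $\partial Y$ to be short. His proof moves a surface by elementary moves while $\partial Y$ is held fixed, and his examples are products of high powers of partial pseudo-Anosov maps. In the geometric picture, completed in [14, 6], a long run of moves in $Y$ sweeps out a long region lying alongside the Margulis tubes of $\partial Y$. We use this as a means of construction. Runs in disjoint subsurfaces can be given independent lengths, and by choosing these lengths we control where Brownian motion goes.

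### Statements of results

Let $S$ be a closed oriented surface of genus $g$, and let $\Gamma\subset\mathrm{PSL}_2(\mathbf C)$ be a discrete group isomorphic to $\pi_1(S)$, without parabolics. Then $N=\mathbf H^3/\Gamma$ is homeomorphic to $S\times\mathbf R$ [4]. The group is *singly degenerate* if exactly one end of $N$ is geometrically finite. We call that end the *funnel*. The critical exponent of such a group is $2$ [9].

A *conformal density of dimension 2* is a nonzero finite measure $\mu$ on the sphere with
$$\mu(\gamma A)=\int_A|\gamma'|^2\,d\mu\qquad(\gamma\in\Gamma).$$
The Poisson integral identifies these measures, preserving order, with the positive harmonic functions on $N$.

**Theorem A.** *Let $g\ge3$. The boundary of every Bers slice of $S$ contains a dense set of singly degenerate groups without parabolics whose limit sets carry a continuum of mutually singular, non-atomic conformal densities of dimension $2$. Each of these limit sets carries $2^{\aleph_0}$ ergodic conformal densities of dimension $2$, no two proportional.*

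Thus one end homeomorphic to $S\times[0,\infty)$ can account for a continuum of minimal positive harmonic functions. For ends of Riemann surfaces of infinite genus, the counting of such functions goes back to Heins [11]. We do not know what happens when $g=2$.

We deduce Theorem A from the following statement, which says that Brownian motion coming in from the degenerate end remembers a real parameter.

**Theorem B.** *Let $g\ge3$. For a dense set of groups in the boundary of any Bers slice, the quotient $N$ is singly degenerate without cusps and has the following structure. There are compact sets $K_n$, separating the two ends and exiting the degenerate one, continuous functions $\tau_n\colon K_n\to[0,1]$ taking every value in $[\frac13,\frac23]$, and numbers $\epsilon_n\to0$. If $m>n$, $z\in K_m$ and $\tau_m(z)\in[\frac13,\frac23]$, then with probability at least $1-\epsilon_n$ Brownian motion from $z$ hits $K_n$, and does so first at a point $w$ with*
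$$|\tau_n(w)-\tau_m(z)|\le\epsilon_n .$$

### The examples

Here is an informal description. Suppose that a long thick region runs alongside a very deep Margulis tube. Seen from the thick region, an excursion into the tube is a jump, of length greater than $r$ with probability about $r^{-2}$. The variance of the jumps diverges logarithmically. One-dimensional walks of infinite variance tend to overshoot a distant target (compare Spitzer [16]). In our case, a path starting at distance $r$ from a given point first crosses it by a jump which lands at a distance $r'$ with $\log\log r'$ close to $\log\log r$. A tube therefore transmits the number $\log\log r$ with an additive error that is bounded in probability.

In a manifold without cusps every tube comes to an end, so this number must be handed on to another tube. We take two disjoint subsurfaces, and hence two parallel thick regions, and join them frequently. Between consecutive joins one region is enormously longer than the other. A path which lands in the long region soon reaches the short one, and the short one runs alongside the next tube.

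The estimates are borderline, so we need the relation between moves and geometry in a more exact form than [13] provides. We obtain it by gluing pieces along totally geodesic thrice-punctured spheres, as in Agol [1]. We then remove the cusps by long Dehn fillings, as in Thurston [19] and Bonahon–Otal [5].

### Outline of the paper

Section 2 constructs a cusped manifold $M$ and shows how to fill it. Section 3 collects estimates for Green's functions on $M$. Section 4 proves Theorem B from two lemmas, one for the passage through a tube and one for the change of regions. Theorem A is deduced in Section 5.

## 2 Subsurfaces and blocks

### Blocks

Let $Y$ be a compact connected oriented surface of negative Euler characteristic, other than a pair of pants. Let $P,P'$ be pants decompositions of $Y$ with no curve in common. By Thurston's hyperbolization theorem, $Y\times\mathbf R$ has a geometrically finite structure whose parabolics are $\partial Y$, the curves of $P$ on the bottom, and the curves of $P'$ on the top. Its convex core $Q(Y;P,P')$ has finite volume and is bounded by totally geodesic thrice-punctured spheres.

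Doubling this core along its top gives a *block over $Y$*. It represents a move from $P$ to $P'$ and back. Its top and bottom are both copies of $Y\setminus P$.

Assume $g\ge3$. Choose a two-component multicurve $\beta$ which cuts $S$ into two pieces, of genera $1$ and $g-2$. Choose nonseparating curves $\alpha_0,\alpha_1$ in these pieces, and cut along them to obtain connected surfaces $Y_0,Y_1$. Neither is a pair of pants. The indices of $\alpha_n$ and $Y_n$ are read modulo $2$.

Extend $\alpha_0\cup\alpha_1\cup\beta$ to a pants decomposition $P$. Using $P$, fix one block over each of the five surfaces
$$Y_0,\qquad Y_1,\qquad S\setminus(\alpha_0\cup\alpha_1),\qquad S\setminus\alpha_0,\qquad S\setminus\alpha_1 .$$
A block of the third kind is a *junction*. A block of one of the last two kinds is a *gate*.

Let $\Gamma_0$ be a maximal cusp in the boundary of the Bers slice of a Riemann surface $X$, with parabolic curves $P_0$. After moving our choices by a mapping class, $P$ and $P_0$ have no curve in common. Cut $\mathbf H^3/\Gamma_0$ along the thrice-punctured spheres in the boundary of its convex core, keep the piece containing the funnel, and attach $Q(S;P_0,P)$. This is the *base*. Its top is $S\setminus P$.

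We now stack blocks on the base. A block over $Y$ is glued by the canonical isometries to those top pants which lie in $Y$. After each step the top is again a totally geodesic copy of $S\setminus P$, which we call a *level*.

In each piece, choose disjoint cusp neighborhoods so that the corresponding curves of $S$ have a fixed small horocyclic length $\ell_0$. A rank one cusp of a piece is then a slab
$$x\in\mathbf R/\ell_0\mathbf Z,\quad 0\le y\le b,\quad t\ge1,\qquad ds^2=\frac{dx^2+dy^2+dt^2}{t^2},$$
and $b$ takes finitely many values. The slabs match under the gluings.

In our stack every curve of $P$ will be interior to infinitely many of the subsurfaces. Each chain of slabs then closes up to form a rank two cusp, in which $y$ ranges over a circle $\mathbf R/H\mathbf Z$. We call $H$ the *width* of the cusp. The result is a complete hyperbolic manifold $M$, homeomorphic to the complement in $S\times\mathbf R$ of a locally finite link of horizontal curves.

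The *thick part* of $M$ is the complement of the open cusp neighborhoods. We put $t=1$ there. The thick part of each block is compact and connected.

### The choice of lengths

Put
$$r_n(s)=\exp\exp(n^{10}+n^9s),\qquad 0\le s\le1 .$$
When $n$ is understood, we write
$$\kappa=\exp(n^{10}),\qquad J=\lfloor\kappa^{40}\rfloor,\qquad\delta=\kappa^{-36},\qquad a=r_n(1)^{10}.$$
For $0\le i\le J$ set
$$p_i=\lfloor r_n(i/J)\rfloor,\qquad q_i=\lfloor r_{n+1}(1-i/J)\rfloor,$$
except that $p_0=0$ and $q_J=0$.

The stack consists of *stages*, one for each $n\ge n_0$, where $n_0$ is large. Stage $n$ begins with *gate $n$*, a block over $S\setminus\alpha_n$, and ends with gate $n+1$. Between these are $J$ *loops*, separated by $J-1$ junctions. The $i$th loop consists of

- a run of $p_i-p_{i-1}$ blocks over $Y_n$, its *short bridge*, and
- a run of $q_{i-1}-q_i$ blocks over $Y_{n+1}$, its *long bridge*.

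Since $Y_0$ and $Y_1$ are disjoint, the two bridges run in parallel between the same two blocks.

For large $n$ we have:

**(2.1)** $\kappa\le\log r\le\kappa^2$ whenever $r_n(0)\le r\le r_{n+1}(1)$.

**(2.2)** Each short bridge has at least $e^{\kappa/2}$ blocks, and each long bridge has at least $a$.

**(2.3)** $p_{i+1}\le(1+\delta)p_i$ and $q_{i-1}\le(1+\delta)q_i$ for $1\le i\le J-1$.

Indeed, the derivatives of $\log r_n$ and $\log r_{n+1}$ lie between $1$ and $\kappa^3$, while $r_n(0)=e^\kappa$ and $\log r_{n+1}(0)\ge e^{9n^9}\log r_n(1)$.

### Tracks and cusps

The *short track* $K_n$ is the thick part of the union of the gates, junctions and short bridges of stage $n$. The *long track* $L_n$ is defined in the same way using the long bridges. Away from the base, $M$ has three kinds of cusps.

1. The *main cusp* $T_n$ corresponds to $\alpha_n$. Its boundary torus starts in gate $n-1$, runs along $L_{n-1}$, passes through gate $n$, and runs along $K_n$ to gate $n+1$. It then returns by the same route on the other side of $\alpha_n$.
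2. Each loop has two *loop cusps*, corresponding to the components of $\beta$. Their boundaries run up one bridge and down the other.
3. The remaining cusps are *small*: each meets at most two blocks.

The widths of $T_n$, $T_{n+1}$ and the loop cusps of stage $n$ satisfy $\log H\le2\kappa^2$.

This list shows that $K_n$ separates the later stages from the earlier ones. It also shows that a path from $K_{n+1}$ cannot reach $K_n$ before it reaches $L_n$.

We need coordinates on the tracks. On the thick part of each of the two bridge blocks, fix a Lipschitz function to $[0,1]$ which is $0$ on the bottom and $1$ on the top. Take it linear in $y$ along the annuli corresponding to $\partial Y_0$ or $\partial Y_1$, and constant along each of the other cusp boundaries.

Use these functions to count bridge blocks, giving junctions and gates length zero. We obtain $p\colon K_n\to\mathbf R$, the distance from gate $n$, and $q\colon L_n\to\mathbf R$, the distance from gate $n+1$. On the $i$th junction, $p=p_i$ and $q=q_i$.

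### Filling the cusps

We use the geometrically finite Dehn filling theorem in the following form ([5, 7]; see also [10]). Suppose a geometrically finite manifold has only rank two cusps. Choose some of them, and a sequence of distinct slopes on each. Eventually the filled manifolds are geometrically finite, with the same conformal boundary and with only the unfilled cusps. After isotopy, their metrics converge smoothly to the original metric on compact sets.

**Lemma 2.1.** *Let $D_j\subset M$ be compact sets, only finitely many of which meet the part below any given level. Prescribe a $C^\infty$ neighborhood of the metric on each $D_j$. Then all the cusps of $M$ can be filled so as to give a singly degenerate manifold $N$ without cusps, with conformal boundary $X$, whose metric on each $D_j$ lies in the prescribed neighborhood.*

*Proof.* Fix a strictly convex surface $S_-$ in the funnel. Enlarge the family so that it covers the unit neighborhood of the thick part above $S_-$. Shrink the prescribed neighborhoods so that $S_-$ stays strictly convex and lengths change by a factor of at most $2$.

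Enumerate the cusps and fill them one at a time. At each step choose a level $\Sigma$ above the current cusp and above all earlier modifications. The double along $\Sigma$ of the part below $\Sigma$ is geometrically finite, with only rank two cusps. Fill the current cusp and its mirror image symmetrically, along long slopes which meet the horizontal slope once.

By Marden's isomorphism theorem the reflection is still realized by an isometry, so $\Sigma$ is still totally geodesic. Thrice-punctured spheres are rigid. We may therefore cut along $\Sigma$ and reattach the unchanged upper part of $M$. Near compact subsets of $\Sigma$ the approximating maps converge to the canonical isometry, so we may adjust them to agree with the identity on the upper part.

Thus the $i$th filling affects finitely many $D_j$. It changes the metric as little as we wish on these and on any chosen compact set $C_i$. Let $C_i$ contain $C_{i-1}$, the solid tori already inserted, and the ball of radius $i$ about a basepoint. With summable changes we obtain a complete hyperbolic limit $N$ whose metric lies in the prescribed neighborhoods.

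Filling a horizontal curve along a slope which meets the horizontal slope once preserves a product structure. Hence $N\cong S\times\mathbf R$. Below $S_-$ is a funnel. Its conformal boundary is $X$ at every step, and is determined continuously by the fundamental forms of $S_-$, so it is $X$ in the limit.

The injectivity radius of $N$ is bounded below on the funnel and on the image of the thick part. The components of the remainder are compact solid tori, so there are no cusps. Essential loops of bounded length exit the upper end, which is therefore degenerate. ∎

## 3 Green's functions

In this section and the next we work in the stages of $M$ with $n$ large. The letters $C,c$ denote positive constants independent of $n$.

### Energy and resistance

Write $Df$ for the Euclidean gradient in the cusps and the ordinary gradient in the thick part. Let $d\omega$ be $dx\,dy\,dt/t$ in the cusps and volume in the thick part. The Dirichlet form of $M$ is
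$$E(f,f')=\int Df\cdot Df'\,d\omega .$$
We write $E(f)=E(f,f)$, and $E(f;A)$ for the energy on a set $A$. The $j$th *layer* of a cusp is $\{2^j\le t\le2^{j+1}\}$.

Fix $e_0<1/10$ such that the thick part of each block contains a ball of radius $e_0$. Let $\bar f(w)$ be the mean of the lift of $f$ over the $e_0$-ball about a lift of $w$. Let $R(w,w')$ be the least number $R\ge1$ such that
$$|\bar f(w)-\bar f(w')|^2\le R\,E(f)\quad\text{for all }f .$$

**Lemma 3.1.**

1. *If $w,w'$ lie in a chain of $d$ consecutive blocks of a track, then $R(w,w')\le Cd$.*
2. *Suppose $w$ has height $t\le CH$ in a cusp of width $H$, and lies within bounded distance of the vertical geodesic over a boundary point $w'$. Then $R(w,w')\le Ct$. This estimate uses only the energy in a bounded neighborhood of the vertical segment.*
3. *If $w,w'$ lie on the boundary of a cusp and their $y$-coordinates differ by at most $d$, where $2\le d\le H$, then $R(w,w')\le Cd/\log d$.*

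*Proof.* A ball of bounded radius in $\mathbf H^3$, centered over a point $w$ of height $t\le CH$, covers its image $B$ with multiplicity at most $Ct$. By the Poincaré inequality,
$$\text{the mean of }|f-\bar f(w)|^2\text{ over this ball is at most }Ct\,E(f;B).\tag{3.1}$$
In the thick part this holds with $t=1$. Summing along a chain of balls and applying Cauchy–Schwarz gives (1). It also gives (2), since the heights form a geometric progression.

For (3), go up to height $2^j\le\sqrt d$, across, and down. The vertical parts contribute at most $C\sqrt d\,E(f)$ to the squared difference. The horizontal part uses $Cd/2^j$ balls, so it contributes at most $Cd$ times the energy in a bounded number of layers around the $j$th. There are at least $c\log d$ choices of $j$, and for one of them that energy is at most $CE(f)/\log d$. ∎

### Estimates for Green's functions

Let $U\subset M$ be a domain with nonempty piecewise smooth boundary, and let $z\in U$ be a thick point. Let $u$ be the minimal Green's function of $U$ with pole $z$, extended by zero. Let $\nu$ be the exit distribution of Brownian motion from $z$. We normalize so that $\Delta u$ is $\nu$ minus the unit mass at $z$.

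A *test function* is a Lipschitz function on $\overline U$ which is constant near $z$, vanishes outside finitely many blocks, and is constant at large height in each cusp.

**Lemma 3.2.**

1. *For every test function, $\int\eta\,d\nu=\eta(z)-E(u,\eta)$.*
2. *For every $m>0$, $E(u;\{u\le m\})\le m$.*
3. *Suppose $U$ is a component of the complement of a track. If $w\notin B(z,1)$, then for every $w'$,*
$$u(w)\le C\big(u(w')+R(w,w')\big).$$

*Proof.* For compactly supported functions, (1) is the equation for $\Delta u$. A constant in a rank two cusp can be cut off at great height with arbitrarily small energy, which gives the general case. For (2), apply Green's formula to $\min(u,m)$ on an exhaustion of $U$.

For (3), first consider a point within $2e_0$ of the track. Brownian motion started near it is killed within unit time with probability at least $c$. So the expected time spent near this point is bounded, and $\bar u\le C$ there. If $w$ is such a point, subharmonicity gives $u(w)\le C$. Together with the superharmonicity of $u$ in $U$, the same observation gives $\bar u(w')\le u(w')+C$ for every $w'$.

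For the remaining $w\in U$, Harnack's inequality gives $u\ge m:=c\,u(w)$ on the $e_0$-ball about $w$. Apply the definition of $R$ to $\min(u,m)$ and use (2):
$$m\le u(w')+C+\sqrt{R(w,w')\,m}.$$
This proves (3). ∎

### Extending functions into a cusp

Let $f(y)$ be a Lipschitz function on the boundary of a cusp of width $H$. Its *averaging extension* $\tilde f(y,t)$ is the mean of $f$ over the interval of length $l=\min(t-1,H)$ centered at $y$. This is constant for $t\ge H+1$. Below that height, differentiation shows that $|D\tilde f|$ is at most twice the mean $A_l|f'|$ of $|f'|$ over the same interval. We will use Young's inequality in the form
$$\int(A_l\phi)^2\,dy\le\min\big(\|\phi\|_2^2,\ \|\phi\|_1^2/l\big).\tag{3.2}$$

## 4 The proof of Theorem B

Theorem B follows from two lemmas about Brownian motion in $M$. The first says that a main cusp transmits the parameter $s$.

**Lemma 4.1 (Crossing a gate).** *Let $n$ be large, and let $z\in K_n$ have $p(z)=r_n(s)$ with $s\in[\frac14,\frac34]$. With probability at least $1-Cn^{-7/4}$, Brownian motion from $z$ hits $L_{n-1}$, and does so first at a point where $q=r_n(s')$ with $|s'-s|\le n^{-2}$.*

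The second passes the parameter from the long track to the short one.

**Lemma 4.2 (Changing tracks).** *Let $n$ be large, and let $z\in L_n$ have $q(z)=r_{n+1}(s)$ with $s\in[\frac15,\frac45]$. With probability at least $1-n^{-2}$, Brownian motion from $z$ hits $K_n$, and does so first at a point where $p=r_n(s')$ with $|s'-(1-s)|\le n^{-2}$.*

*Proof of Theorem B, assuming the lemmas.* Define $\sigma_n$ on $K_n$ by $p=r_n(\sigma_n)$, with $\sigma_n=0$ where $p\le r_n(0)$. Put $\tau_n=\sigma_n$ for even $n$ and $\tau_n=1-\sigma_n$ for odd $n$.

Let $z\in K_{n+1}$ have $\tau_{n+1}(z)\in[\frac14,\frac34]$. By the lemmas and the strong Markov property, with probability at least $1-Cn^{-7/4}$ the motion hits $K_n$, first at a point $w$ with
$$|\tau_n(w)-\tau_{n+1}(z)|\le2n^{-2}.$$

Exhaust the component of $M\setminus K_n$ containing these starting points by relatively compact, piecewise smooth domains. The starting points form a compact set. So for one such domain, with closure $D_n$, the same estimate holds with the added requirement that the path stay in $D_n$, after increasing $C$ by $1$. Since $D_n$ lies in the stages numbered $n$ and higher, Lemma 2.1 applies to the family $\{D_n\}$.

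The exit distribution from $D_n$ depends weakly continuously on the metric and the starting point. We can therefore choose $N$ so that, for all large $n$, the estimate holds in $N$ with both the displacement and the probability of failure at most $n^{-3/2}$.

The sets $K_n$ separate the ends of $N$, and a path coming in from the degenerate end meets them in order. Put $\epsilon_n=\sum_{j\ge n}j^{-3/2}$. Discard finitely many indices so that $\epsilon_n<1/12$ and the estimate holds for all remaining $n$. Iterating it gives the assertion about Brownian motion.

Finally, include among the sets of Lemma 2.1 a compact set in the base which carries $\pi_1(S)$. The holonomy of $N$ can then be made as close to $\Gamma_0$ as we wish. A singly degenerate group without parabolics lies in the boundary of the Bers slice of its conformal boundary [8], and maximal cusps are dense in that boundary [12]. This proves density. ∎

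### Crossing a gate

*Proof of Lemma 4.1.* Let $u$ and $\nu$ be the Green's function and exit distribution for the component of $M\setminus L_{n-1}$ containing $z$. Write $T=T_n$ and $r_*=p(z)$. Lemmas 3.1(1) and 3.2(3) and the maximum principle give $u\le Cr_*$ outside $B(z,1)$. Hence
$$E\big(u;M\setminus B(z,1)\big)\le Cr_* .\tag{4.1}$$

Let $d$ be the function equal to $p$ on $K_n$ and to $q$ on $L_{n-1}$. It measures distance from gate $n$. Extend it over $T$ independently of $t$, and put
$$\rho=d+t-1 .$$
Let $\psi$ be $1$ on $[0,1]$, $0$ on $[2,\infty)$, and linear between. Below, $r$ lies in $[r_n(\frac15),r_n(\frac45)]$, and $k=\log r$.

**Step 1: cutoff functions.** Define $\eta_r=\psi(\rho/r)$ on $K_n\cup L_{n-1}\cup T$. On each long bridge of stage $n$, interpolate linearly in $q$ between the values at its ends. Put $\eta_r=0$ on the thick parts of the later stages. Use the averaging extension in the remaining cusps of the domain. It is constant in the small cusps.

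In each loop cusp, separate the contributions of the two bridges to the derivative of the boundary values. This gives
$$|D\eta_r|\le f_1+f_2,$$
where $f_2$ collects the contributions of the long bridges, in the thick part, the loop cusps and $T_{n+1}$. The total variation of $\eta_r$ along $L_n$ is $1$, and its slope is at most $C/a$. There are at most $C\kappa^2$ relevant layers. So (3.2) gives
$$\int f_2^2\,d\omega\le C\kappa^2/a .\tag{4.2}$$

The function $f_1$ has the following properties.

- The integral of $f_1^2$ over the thick part is at most $C/r$.
- Its integral over each layer of $T$ is at most $C/r$, and $f_1=0$ in $T$ for $t>2r+1$.
- Its integral over the union of the $j$th layers of the loop cusps is at most $C\min(1/r,\delta2^{-j})$. At most $C\kappa^2$ values of $j$ occur.

The first two are immediate. For the third, let $b_i$ be the lengths of the short bridges meeting $\{r\le p\le2r\}$. By (2.3), $b_i\le C\delta r$ and $\sum b_i\le Cr$. So $\sum b_i/r^2\le C/r$ and $\sum(b_i/r)^2\le C\delta$, and (3.2) applies. Summing over layers,
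$$\int f_1^2\,d\omega\le Ck/r .\tag{4.3}$$

Take $r=r_*^2$. Then $\eta_r=1$ near $z$. Lemma 3.2(1) and (4.1)–(4.3) give
$$\nu\{q\le2r_*^2\}\ge1-C\kappa\,r_*^{-1/2}\ge1-n^{-2}.$$
Since $2r_*^2\le r_n(s+n^{-2})$, it remains to prove that
$$\theta:=\nu\{q\le r_n(s-n^{-2})\}\le Cn^{-7/4}.$$

**Step 2: an upper bound in the main cusp.** We claim that for $r\le r_*/8$,
$$u\le Cr/k\quad\text{on }T\cap\{\rho\le2r\}.\tag{4.4}$$
Lemmas 3.1(3) and 3.2(3), with $w'$ in gate $n$, give
$$u\le C\,\frac{d+2}{\log(d+2)}\le C(\sqrt r+d/k)$$
on the boundary of $T\setminus B(z,1)$.

The torus $\partial T$ passes through gate $n$ twice. Choose either passage, and lift $y$ to a real coordinate vanishing there. Then $d\le C|y|$. The Laplacian on functions of $(y,t)$ is
$$\Delta=t^2(\partial_y^2+\partial_t^2)-t\,\partial_t,$$
so $\sqrt{y^2+t^2}$ is harmonic. The function $u$ is bounded off $B(z,1)$, and Brownian motion leaves $T$ almost surely. The maximum principle therefore gives
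$$u\le C\big(\sqrt r+\sqrt{y^2+t^2}/k\big).$$
Using both passages, we obtain (4.4).

**Step 3: an integral bound on the short track.** Put $r_1=r_*/8$. Choose one passage of $\partial T$ through gate $n$. Let $y=0$ at its upper edge, with $y>0$ along $K_n$. We claim that, along this side of $\partial T$,
$$\int_{\{y>0,\ 2\le p\le r_1\}}\frac{u(x,y,1)}{y^2}\,dx\,dy\le C.\tag{4.5}$$

Let $\lambda=\psi(\rho/r_1)-\psi(\rho)$ on the component of $T\cap\{\rho\le2r_1\}$ containing our passage, and let $\lambda=0$ on the rest of $T$. Put
$$\chi=\frac12\Big(1-\frac{y}{\sqrt{y^2+t^2-1}}\Big).$$
For $t=1$ and $y>0$ we have $\chi=0$ and $\partial_t\chi=1/(2y^2)$. For $t=1$ and $y\le0$ we have $u=0$. On the support of $\lambda$, the quantity $\sqrt{y^2+t^2-1}$ is comparable to $\rho$, and direct calculation gives
$$|D\chi|\le C/\rho,\qquad\Delta\chi=-\frac{3t^2y}{2(y^2+t^2-1)^{5/2}} .$$

The function $\lambda\chi$, extended by zero over the rest of the domain, is a test function with values in $[0,1]$. So $|E(u,\lambda\chi)|\le1$. Integration by parts in $T$ gives
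$$\int_{t=1}u\lambda\,\partial_t\chi\,dx\,dy=-E(u,\lambda\chi)+\int(\chi\,Du-u\,D\chi)\cdot D\lambda\,d\omega-\int u\lambda\,\Delta\chi\,d\mathrm{vol}.$$

In the middle integral, the region $1\le\rho\le2$ contributes a bounded amount. Write $k_1=\log r_1$. The region $r_1\le\rho\le2r_1$ has $\omega$-measure at most $Cr_1k_1$. There $|D\lambda|$ and $|D\chi|$ are at most $C/r_1$. Both $u$ and its energy on this region are at most $Cr_1/k_1$, by (4.4) and Lemma 3.2(2). So this region also contributes a bounded amount.

In the last integral, $u\le C\rho$ by Lemmas 3.1 and 3.2(3), and $|\Delta\chi|\,d\mathrm{vol}\le C\rho^{-4}d\omega$. The region $2^j\le\rho\le2^{j+1}$ contributes at most $C(j+1)4^{-j}$. This proves (4.5).

**Step 4: a lower bound at each scale.** We may assume $\theta\ge n^{-2}$. Let $r_n(s-n^{-2})\le r\le r_*/100$, and put
$$m=1+\max\{u(w):w\in K_n,\ r/2\le p(w)\le2r\}.$$
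The function $\eta_r$ vanishes near $z$, and equals $1$ on the set defining $\theta$. Hence
$$\theta\le\int|Du|\,(f_1+f_2)\,d\omega .$$

On the support of $f_1$ we have $u\le C(m+t)$. For points of $T$ with $t\ge r/2$ this follows from (4.4). Every other point of the support lies within bounded distance of a point of $K_n\cup L_{n-1}$ with $r/2\le d\le2r$, or of the vertical geodesic over such a point. There the bound follows from Lemmas 3.1 and 3.2(3).

Now apply Cauchy–Schwarz and Lemma 3.2(2) separately on the following regions.

- The region $t\le2m$ contributes at most $C\sqrt{mk/r}$ to $\int|Du|f_1\,d\omega$, by (4.3).
- A layer of $T$ with $2^j\ge m$ contributes at most $C\sqrt{\min(2^j,r/k)/r}$, by (4.4). The sum over $2^j\le2r+1$ is at most $C(\log k)/\sqrt k$.
- For each $j$ with $2^j\ge m$, the $j$th layers of the loop cusps contribute at most $C\sqrt\delta$. The sum over $j$ is at most $C\kappa^2\sqrt\delta$.

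By (4.1) and (4.2), the term with $f_2$ is at most $C\kappa\sqrt{r_*/a}$. Using (2.1), we conclude that
$$\theta\le C\sqrt{mk/r}+\kappa^{-1/3}.$$
Thus some $w\in K_n$ with $r/2\le p(w)\le2r$ has $u(w)\ge c\,\theta^2r/k$.

Let $w'\in K_n$ lie on our side of $\partial T$, with $|p(w')-p(w)|\le c_1\theta^2r$. For fixed $c_1$ and large $n$ we have $\log(c_1\theta^2r)\ge k/2$. So Lemma 3.1(3) gives $R(w,w')\le Cc_1\theta^2r/k$. If $c_1$ is small enough, Lemma 3.2(3) forces $u(w')\ge c\,\theta^2r/k$. Therefore
$$\int_{\{y>0,\ r/4\le p\le4r\}}\frac{u(x,y,1)}{y^2}\,dx\,dy\ge\frac{c\,\theta^4}{\log r}.$$

Sum this over the powers of two in the permitted range of $r$. The regions of integration have bounded overlap. Since
$$\log\log r_*-\log\log r_n(s-n^{-2})=n^7,$$
the sum of $1/\log r$ is at least $cn^7$. Comparison with (4.5) gives $\theta^4n^7\le C$, as required. ∎

### Changing tracks

*Proof of Lemma 4.2.* If $z$ lies in a junction there is nothing to prove. Otherwise write $r=q(z)$, $T=T_{n+1}$ and $h=\delta^{1/4}r$.

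Take the two outermost junctions with $q\in[r/2,2r]$. Let $V$ be the domain formed by

- the thick parts of the long bridges between these junctions,
- the loop cusps and small cusps meeting these bridges, and
- the two strips of $T\cap\{t<h\}$ lying over this portion of $L_n$.

The boundary of $V$ consists of a subset of $K_n$, the *ceiling* $\{t=h\}$, and the vertical *sides* at the ends of the strips. By the definitions of $p_i$ and $q_i$, every point of $\partial V\cap K_n$ satisfies the conclusion of the lemma. It suffices to bound the probabilities of leaving through the ceiling and the sides. Brownian motion does leave $V$ almost surely, by Lemma 3.2(1) applied to the constant $1$.

Let $u$ be the Green's function of $V$ with pole $z$. It is at most the Green's function of the complement of $K_n$. By (2.3), $z$ is within $C\delta r$ blocks of a junction. As in (4.1), we obtain
$$E\big(u;M\setminus B(z,1)\big)\le C\delta r .\tag{4.6}$$

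**The ceiling.** Use the test function which equals $\max(0,2t/h-1)$ in the strips and vanishes elsewhere. Its energy is at most $Cr/h^2$. By Lemma 3.2(1) and (4.6), the probability of leaving through the ceiling is at most
$$C\sqrt{\delta r\cdot r/h^2}=C\delta^{1/4}.$$

**The sides.** Consider one end of the portion of track, the other being treated in the same way. Fix a large constant $C_1$. Choose junctions $v_1,\dots,v_I$, in order between $z$ and this end, at $q$-distance at least $C_1h$ from each other, from $z$ and from the end. Since $\delta r\le h$, we can take
$$I\ge c\,\delta^{-1/4}=c\kappa^9 .$$

In each strip, orient $y$ away from $z$, and let $[y_i,y_i+b]$ be the interval occupied by $v_i$. Put
$$\phi_i=\min\Big(1,\max\Big(0,\frac{y-y_i}{bt}\Big)\Big).$$
On the bridges and their loop and small cusps, put $\phi_i=0$ before $v_i$ and $\phi_i=1$ beyond it. This is continuous on $V$, because the thick part of $v_i$ is not in $V$. The hyperbolic gradient of $\phi_i$ is bounded, and is supported within bounded distance of two vertical segments over $v_i$.

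Let $E_i$ be the energy of $u$ in a somewhat larger bounded neighborhood of these segments. The function $u$ vanishes on the thick part of $v_i$. By Lemma 3.1(2) and (3.1), the mean of $u^2$ over a ball of bounded radius, centered at height $t$ on either segment, is at most $CtE_i$. The image of such a ball has volume at most $C/t$, and $C\log h$ balls cover the support of the gradient. Hence
$$\int u^2|D\phi_i|^2\,d\omega\le C\kappa^2E_i,\qquad E(\phi_i)\le C .$$

Put $e_i=E(u;\{\phi_i=1\})$. Since $\phi_i^2u$ vanishes on $\partial V$ and near $z$, we have $E(u,\phi_i^2u)=0$. It follows that
$$e_i\le E(\phi_iu)=\int u^2|D\phi_i|^2\,d\omega\le C\kappa^2E_i .$$
For $C_1$ and $n$ large, the spacing of the junctions and (2.2) give $E_i\le e_{i-1}-e_{i+1}$. Since $e_{i+1}\le e_i$, we obtain
$$e_{i+1}\le(1-c\kappa^{-2})\,e_{i-1}.$$
With (4.6) and (2.1), this yields $e_{I-1}\le C\exp(\kappa^2-c\kappa^7)$.

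The probability of leaving through the sides at this end is at most
$$\int\phi_I\,d\nu=|E(u,\phi_I)|\le C\sqrt{e_{I-1}} .$$
For large $n$, the bounds for the ceiling and the two ends add up to less than $n^{-2}$. ∎

This completes the proof of Theorem B.

## 5 The proof of Theorem A

Let $N=\mathbf H^3/\Gamma$ be given by Theorem B. Because of its funnel, $N$ has a Green's function $G$. Fix a thick point $o$ in the funnel, below all the $K_n$. In this section constants may depend on $N$. By the maximum principle, $G(o,\cdot)\le C$ outside a small ball about $o$.

### The densities

For $s\in[\frac13,\frac23]$, choose $z_m\in K_m$ with $\tau_m(z_m)=s$. By Theorem B, Brownian motion from $z_m$ reaches a fixed compact set with probability at least $1/2$. Hence
$$c\le G(o,z_m)\le C .$$
By Harnack's inequality, a subsequence of $G(\cdot,z_m)$ converges locally uniformly to a positive harmonic function $h_s$. Let $\mu_s$ be the corresponding conformal density.

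In the funnel, $h_s(w)$ is at most a constant times the probability that Brownian motion from $w$ reaches the convex surface $S_-$. This tends to $0$ as $w$ goes out the funnel, since $e^{-\operatorname{dist}(\cdot,S_-)/2}$ is superharmonic beyond distance $1$. So the lift of $h_s$ tends to $0$ at every point of the domain of discontinuity. Therefore $\mu_s$ is supported on the limit set.

### Mutual singularity

For a function $f$ which is nonnegative and superharmonic on $N$, let $f^{(n)}$ be its balayage onto $K_n$. Thus $f^{(n)}(w)$ is the expected value of $f$ at the first visit to $K_n$, counted as zero if there is no visit. We use the following standard facts (see [15]).

- The balayage is the Green potential of a positive measure $\nu_n[f]$ on $K_n$, and this measure is additive in $f$.
- If $f=G(\cdot,z)$ with $z\notin K_n$, then $\nu_n[f]$ is the hitting distribution on $K_n$ from $z$.

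If $f$ is harmonic and tends to $0$ in the funnel, the maximum principle gives $f^{(n)}=f$ on the funnel side of $K_n$. Hence
$$f(o)=\int G(o,w)\,d\nu_n[f](w)\le C\,\nu_n[f](K_n).\tag{5.1}$$

Uniform convergence on $K_n$ implies uniform convergence of the balayages, and so weak convergence of their measures. Theorem B therefore gives
$$\nu_n[h_s]\big(\{|\tau_n-s|>\epsilon_n\}\big)\le\epsilon_n .$$

Let $s\ne s'$, and let $f$ be the harmonic function on $N$ corresponding to the measure $\min(\mu_s,\mu_{s'})$. Then $h_s-f$ and $h_{s'}-f$ are nonnegative and harmonic. So $\nu_n[f]$ is bounded above by both $\nu_n[h_s]$ and $\nu_n[h_{s'}]$. Once $2\epsilon_n<|s-s'|$, its total mass is at most $2\epsilon_n$. By (5.1), $f(o)=0$. Thus $\mu_s$ and $\mu_{s'}$ are mutually singular.

### Absence of atoms

Suppose $w$ is joined to $o$ by a path of length $\ell$ in the Margulis thick part of $N$. The Poincaré inequality along this path gives $R(w,o)\le C(1+\ell)^2$. The proof of Lemma 3.2(3) applies to $G(\cdot,z_m)$, and in the limit it gives
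$$h_s(w)\le C(1+\ell)^2 .\tag{5.2}$$

Two points on the cylinder of radius $A$ about a geodesic in $\mathbf H^3$, with longitudinal difference $v$ and angular difference $\vartheta\in[0,\pi]$, are at a distance $l$ given by
$$\cosh l-1=\cosh^2\!A\,(\cosh v-1)+\sinh^2\!A\,(1-\cos\vartheta).$$
They are therefore joined on the cylinder by a path of length at most $Cle^{l/2}$. So a geodesic segment of length $L$ from $o$ to a thick point can be replaced by a thick path of length at most $CLe^{L/2}$.

If $\mu_s$ had an atom, then $h_s\ge ce^{2L}$ at distance $L$ along the ray from $o$ toward it. The projected ray would leave every compact set. All thin components of $N$ are compact, so the ray would be in the thick part for arbitrarily large $L$. There (5.2) gives $h_s\le CL^2e^L$, a contradiction.

### Ergodic densities

The conformal densities of dimension $2$ and mass one on the limit set form a compact metrizable convex set, whose extreme points are the ergodic ones. Suppose there were only countably many extreme points. By Choquet's theorem, each $\mu_s$ would be a countable positive combination of them. Two of the $\mu_s$ would then share a component, contradicting mutual singularity.

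The extreme points thus form an uncountable $G_\delta$ subset of a compact metrizable space, which has cardinality $2^{\aleph_0}$. This proves Theorem A. ∎

## References

1. I Agol, *Small 3-manifolds of large genus*, Geom. Dedicata 102 (2003) 53–64.
2. J W Anderson, K Falk, P Tukia, *Conformal measures associated to ends of hyperbolic $n$-manifolds*, Q. J. Math. 58 (2007) 1–15.
3. C J Bishop, P W Jones, *The law of the iterated logarithm for Kleinian groups*, in: Lipa's legacy, Contemp. Math. 211 (1997) 17–50.
4. F Bonahon, *Bouts des variétés hyperboliques de dimension 3*, Ann. of Math. 124 (1986) 71–158.
5. F Bonahon, J-P Otal, *Variétés hyperboliques à géodésiques arbitrairement courtes*, Bull. London Math. Soc. 20 (1988) 255–261.
6. J F Brock, R D Canary, Y N Minsky, *The classification of Kleinian surface groups, II: The ending lamination conjecture*, Ann. of Math. 176 (2012) 1–149.
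7. K Bromberg, *Hyperbolic cone-manifolds, short geodesics, and Schwarzian derivatives*, J. Amer. Math. Soc. 17 (2004) 783–826.
8. K Bromberg, *Projective structures with degenerate holonomy and the Bers density conjecture*, Ann. of Math. 166 (2007) 77–93.
9. R D Canary, *On the Laplacian and the geometry of hyperbolic 3-manifolds*, J. Differential Geom. 36 (1992) 349–367.
10. D Futer, J S Purcell, S Schleimer, *Effective drilling and filling of tame hyperbolic 3-manifolds*, Comment. Math. Helv. 97 (2022) 457–512.
11. M Heins, *Riemann surfaces of infinite genus*, Ann. of Math. 55 (1952) 296–317.
12. C McMullen, *Cusps are dense*, Ann. of Math. 133 (1991) 217–247.
13. Y N Minsky, *Kleinian groups and the complex of curves*, Geom. Topol. 4 (2000) 117–148.
14. Y N Minsky, *The classification of Kleinian surface groups, I: Models and bounds*, Ann. of Math. 171 (2010) 1–107.
15. R M Blumenthal, R K Getoor, *Markov processes and potential theory*, Academic Press (1968).
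16. F Spitzer, *Principles of random walk*, second edition, Springer (1976).
17. D Sullivan, *Growth of positive harmonic functions and Kleinian group limit sets of zero planar measure and Hausdorff dimension two*, in: Geometry Symposium, Utrecht 1980, Lecture Notes in Math. 894 (1981) 127–144.
18. D Sullivan, *Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups*, Acta Math. 153 (1984) 259–277.
19. W P Thurston, *Hyperbolic structures on 3-manifolds, II: Surface groups and 3-manifolds which fiber over the circle*, arXiv:math/9801045.
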